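\documentclass[reqno]{amsart}
\usepackage{amssymb,latexsym,amsfonts}
\usepackage[margin=1.4in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Hdg}{\mathrm{Hdg}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}

\begin{document}
\title{Coherent sheaves on K\"ahler threefolds and the Hodge conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct simply connected compact K\"ahler threefolds with Hodge classes of degree four that are not generated by Chern classes of coherent sheaves. Consequently, the K\"ahler version of the Hodge conjecture fails for curve classes in every dimension at least three. This is the case left open by Voisin's counterexample.
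\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a connected compact K\"ahler manifold of dimension $n$, and let
\[
\Hdg^{2p}(M)=H^{2p}(M,\Q)\cap H^{p,p}(M)
\]
be its space of Hodge classes of degree $2p$. For projective $M$, the Hodge conjecture predicts that this space is spanned by classes of subvarieties. Zucker \cite{Zu} observed that this prediction is false for non-projective tori, already for $p=1$. A K\"ahler manifold can have many coherent sheaves and few subvarieties, so it is natural to use Chern classes instead.

Denote by $\Ch^{*}(M)$ the $\Q$-subalgebra of $H^{*}(M,\Q)$ generated by the Chern classes of all coherent analytic sheaves. It consists of Hodge classes and contains the classes of all subvarieties. The {\it K\"ahler version of the Hodge conjecture} is the equality
\begin{equation}\label{HC}
\Ch^{2p}(M)=\Hdg^{2p}(M).
\end{equation}
It is equivalent to the usual conjecture when $M$ is projective. It is trivial for $p=0$ and $p=n$, and for $p=1$ it is the Lefschetz theorem on $(1,1)$-classes.

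Voisin \cite{Vo} disproved (\ref{HC}) for $n=4$ and $p=2$. Using the work of Bando and Siu \cite{BS}, she showed that every coherent sheaf on a very general Weil torus of dimension four has vanishing second Chern class. Products with projective spaces then give counterexamples for $2\le p\le n-2$.

This leaves the case $p=n-1$ of curve classes, which is the only case at issue on a threefold. Here (\ref{HC}) is a theorem for projective manifolds, by the hard Lefschetz theorem. It also holds for all complex tori (see the end of Section 5), so Voisin's examples cannot be adapted within that class. We know of no earlier counterexample for $p=n-1$. Our main result settles this case.

\begin{theorem}\label{thm1}
There is a simply connected compact K\"ahler threefold $X$ with $\Ch^{4}(X)\neq\Hdg^{4}(X)$, and the dimension of $\Hdg^{4}(X)/\Ch^{4}(X)$ can be made arbitrarily large. Moreover, for all integers $n$ and $p$ with $2\le p\le n-1$, the equality (\ref{HC}) fails on some simply connected compact K\"ahler manifold of dimension $n$.
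\end{theorem}

Thus (\ref{HC}) holds for all compact K\"ahler $n$-folds exactly when $p\in\{0,1,n\}$. All our examples are non-projective, and they have no bearing on the projective conjecture.

The simplest example is explicit. Let $S\to\PP^1$ be a general rational elliptic surface, and let $Z\to \PP^1$ be a non-projective elliptic K3 surface with nodal singular fibres. Put $X=S\times_{\PP^1}Z$. Two disjoint sections of $S$ give two disjoint embeddings $\iota_1,\iota_2:Z\to X$. Choose $\sigma\in H^2(Z,\Q)$ of degree one on the elliptic fibres. Although $\sigma$ is not a Hodge class, the difference
\begin{equation}\label{gamma}
\gamma=\iota_{1*}\sigma-\iota_{2*}\sigma\in H^4(X,\Q)
\end{equation}
is one, and we show that $\gamma\notin\Ch^4(X)$.

Let us explain the obstruction. Suppose that a non-projective K\"ahler threefold $X$ is fibred over a projective surface by a map $\pi:X\to S$. Up to torsion, every coherent sheaf is built from reflexive sheaves that have no subsheaves of intermediate rank. These are stable for all K\"ahler classes at once. We apply the Bogomolov inequality to them and let the K\"ahler class degenerate to a class pulled back from $S$. The conclusion is that $\pi_*\Ch^4(X)$ is {\it spanned by pseudo-effective classes}. On the other hand, $\pi_*\Hdg^4(X)$ can be a hyperplane of $\NS(S)_{\Q}$ that meets the pseudo-effective cone in a single ray. The two spaces then differ.

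The reduction to sheaves without subsheaves, followed by the Bogomolov inequality, is the method of Voisin \cite{Vo}. Compare also the inequality of B\u{a}nic\u{a} and Le Potier \cite{BL} on non-algebraic surfaces, and Moriwaki's relative Bogomolov inequality \cite{Mo} for projective families of curves. In Voisin's example the inequality is an equality, which forces flatness. In ours there are many non-flat bundles, and the obstruction comes from the shape of the pseudo-effective cone. The threefolds themselves are non-algebraic relatives of the fibre products studied by Schoen \cite{Sc}.

For these threefolds the failure of (\ref{HC}) can be computed exactly. By a {\it fibration} we mean a surjective holomorphic map with connected fibres. For a fibration $f:S\to B$ of a smooth projective surface over a smooth curve, let $F_S\in \NS(S)_{\Q}$ be the class of a fibre. Let $F_S^{\perp}\subset\NS(S)_{\Q}$ be its orthogonal complement, and let $V_f\subset F_S^{\perp}$ be the span of the irreducible components of the fibres.

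\begin{theorem}\label{thm2}
Let $f:S\to B$ be a fibration of a smooth projective surface over a smooth projective curve. Let $g:Z\to B$ be an elliptic fibration of a non-projective compact K\"ahler surface, with non-constant $j$-invariant. Assume that $f$ and $g$ have no common critical value. Then $X=S\times_B Z$ is a compact K\"ahler threefold, and the projection $\pi:X\to S$ induces an isomorphism
\begin{equation}\label{iso}
\pi_*:\ \Hdg^4(X)/\Ch^4(X)\ \xrightarrow{\ \sim\ }\ F_S^{\perp}/V_f .
\end{equation}
\end{theorem}

Section 2 collects the known results that we use. In Section 3 we prove the positivity statement for $\pi_*\Ch^4(X)$. Section 4 contains the proof of Theorem \ref{thm2}. In Section 5 we deduce Theorem \ref{thm1} and give two further consequences.

\section{Preliminaries on sheaves and surfaces}

Chern classes of coherent sheaves on a compact complex manifold are taken in the sense of Atiyah and Hirzebruch \cite{AH}, that is, by means of real analytic locally free resolutions. We use the following standard properties (see \cite{AH, Gr, Vo}).
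\begin{enumerate}
\item The Chern character is additive in exact sequences. It is multiplicative under tensor product with a vector bundle, and it commutes with pull-back by submersions.
\item The class $\ch(\cF)$ restricts to zero on the complement of the support of $\cF$.
\item We have $c_1(\cF)=c_1(\det\cF)$. If $W$ is an irreducible subvariety of codimension $p$, then $\ch_p(\cO_W)=[W]$.
\item On a K\"ahler manifold, $\ch_p(\cF)$ is a Hodge class.
\end{enumerate}
For line bundles $L$ and $L'$ we have $c_1(L)c_1(L')=\ch_2(L\otimes L')-\ch_2(L)-\ch_2(L')$. Hence $\Ch^4(M)$ is the linear span of the classes $\ch_2(\cF)$.

The analytic input is the Bogomolov inequality on K\"ahler manifolds. It is due to Bando and Siu \cite{BS}; the form stated here is also a special case of Theorem 1.1 in \cite{LZZ}.

\begin{theorem}\label{bog}
Let $\cG$ be a reflexive sheaf of rank $r\geq 1$ on a compact K\"ahler manifold $(M,\omega)$ of dimension $n\ge 2$. If $\cG$ is slope stable with respect to $\omega$, then
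\[
\bigl(2r\,c_2(\cG)-(r-1)c_1(\cG)^2\bigr)\cdot[\omega]^{n-2}\ge0 .
\]
Equivalently, $2r\,\ch_2(\cG)\cdot[\omega]^{n-2}\le c_1(\cG)^2\cdot[\omega]^{n-2}$.
\end{theorem}

Call a sheaf of rank $r\ge 1$ {\it irreducible} if it has no coherent subsheaf of rank $r'$ with $0<r'<r$. An irreducible reflexive sheaf is stable with respect to every K\"ahler form, because the stability condition is empty.

\begin{lemma}\label{gen}
The Grothendieck group of coherent sheaves on a connected compact complex manifold is generated by torsion sheaves and irreducible reflexive sheaves.
\end{lemma}

{\bf Proof. } We use induction on the rank. Let $\cF$ have positive rank. If $\cF$ is not irreducible, it is an extension of two sheaves of smaller rank. If it is irreducible, consider the map $\cF\to\cF^{**}$, whose kernel and cokernel are torsion. The inverse image of a subsheaf of $\cF^{**}$ has the same rank as that subsheaf. So $\cF^{**}$ is irreducible as well.
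\hfill $\Box$

\medskip

Let $S$ be a smooth projective surface. A class $d\in\NS(S)_{\Q}$ is pseudo-effective if and only if $d\cdot H\ge0$ for every ample class $H$. Such a class has a Zariski decomposition $d=P+N$, where $P$ is a nef rational class and $N$ is an effective $\Q$-divisor (\cite{La}, Section 1.4 and Theorem 2.3.19).

\begin{lemma}\label{vert}
Let $f:S\to B$ be a fibration over a smooth curve. Every pseudo-effective class in $F_S^\perp$ lies in $V_f$.
\end{lemma}

{\bf Proof. } Write the class as $P+N$. Since $F_S$ is nef, both $P\cdot F_S$ and $N\cdot F_S$ are non-negative, so both vanish. Therefore $N$ is supported on fibres. We also have $P^2\ge0$ and $F_S^2=0$, so the Hodge index theorem shows that $P$ is a multiple of $F_S$.
\hfill $\Box$

\medskip

Finally we recall how non-projective elliptic surfaces arise. Let $g_0:J\to B$ be a relatively minimal elliptic fibration with a section. The vector space $H^1(B,R^1g_{0*}\cO_J)$ has dimension $p_g(J)$. By Kodaira's theory (\cite{Ko}, \S 11; see also \cite{BHPV}, V.11), it parametrizes a holomorphic family of elliptic surfaces over $B$, with $J$ at the origin. Every member is isomorphic to $J$ locally over $B$, and only countably many members are projective. Small deformations of $J$ are K\"ahler, so we obtain the following.

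\begin{proposition}[Kodaira]\label{kod}
If $p_g(J)>0$, there is a non-projective K\"ahler elliptic surface $g:Z\to B$ which is a deformation of $J$ and has the same $j$-invariant and the same singular fibres.
\end{proposition}

\section{Positivity of the second Chern character}

In this section $X$ is a non-projective compact K\"ahler threefold, and $\pi:X\to S$ is a fibration onto a smooth projective surface. The Gysin map $\pi_*$ is a morphism of Hodge structures, so it sends $\Hdg^4(X)$ to $\NS(S)_{\Q}$.

\begin{lemma}\label{line}
The following statements hold.
\begin{enumerate}
\item Every line bundle on $X$ has degree zero on the general fibre of $\pi$.
\item No proper analytic subset of $X$ maps onto $S$.
\item $c_1(L)^2\cdot\pi^*H\le0$ for every line bundle $L$ on $X$ and every ample class $H$ on $S$.
\end{enumerate}
\end{lemma}

{\bf Proof. } (1) Suppose not. After passing to a positive or negative power, we get a line bundle $L$ that is very ample on the general fibre. Let $A$ be very ample on $S$. The coherent sheaf $\pi_*L\otimes A^{m}$ is globally generated for large $m$. The sections of $L\otimes\pi^*A^{m+1}$ then define a generically injective meromorphic map. So $X$ is Moishezon and K\"ahler, hence projective, which is a contradiction.

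(2) Such a subset would contain a surface mapping onto $S$. The associated line bundle would have positive degree on the general fibre.

(3) We may assume that $H$ is very ample. Let $D\in|H|$ be general. By Bertini's theorem $Y=\pi^{-1}(D)$ is a smooth K\"ahler surface, and it is connected because the fibres of $\pi$ are. The fibre class of $Y\to D$ is a non-zero real $(1,1)$-class of square zero. By (1), it is orthogonal to $c_1(L)|_Y$. The intersection form on $H^{1,1}(Y,\mathbb{R})$ has exactly one positive direction, so $(c_1(L)|_Y)^2\le0$.
\hfill $\Box$

\begin{proposition}\label{pos}
The vector space $\pi_*\Ch^4(X)\subset\NS(S)_{\Q}$ is spanned by the pseudo-effective classes that it contains.
\end{proposition}

{\bf Proof. } It is enough to find generators $\cF$ of the Grothendieck group such that one of the two classes $\pm\pi_*\ch_2(\cF)$ is pseudo-effective. We treat the two types of sheaves in Lemma \ref{gen}.

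Let $\cF$ be a torsion sheaf. By Lemma \ref{line}(2), the image of its support lies in a finite union of irreducible curves $D_i\subset S$. Some product of powers of the ideals of the $D_i$ annihilates $\cF$. So $\cF$ has a finite filtration in which each graded piece is supported over a single $D_i$. We may therefore assume that $\cF$ is supported on $\pi^{-1}(D)$, with $D$ irreducible.

Then $\ch_2(\cF)$ vanishes on $X\setminus\pi^{-1}(D)$, and hence $\pi_*\ch_2(\cF)$ vanishes on $S\setminus D$. The kernel of $H^2(S,\Q)\to H^2(S\setminus D,\Q)$ is spanned by $[D]$. Thus $\pi_*\ch_2(\cF)$ is a rational multiple of an effective class.

Now let $\cG$ be an irreducible reflexive sheaf of rank $r$. Fix a K\"ahler class $\omega$ on $X$ and an ample class $H$ on $S$. For every $t>0$ the class $\pi^*H+t\omega$ is K\"ahler, and $\cG$ is stable with respect to it. Theorem \ref{bog} gives
\[
2r\,\ch_2(\cG)\cdot(\pi^*H+t\omega)\le c_1(\cG)^2\cdot(\pi^*H+t\omega).
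\]
Letting $t\to0$ and using Lemma \ref{line}(3), we obtain
\[
2r\,\pi_*\ch_2(\cG)\cdot H\le c_1(\cG)^2\cdot\pi^*H\le0 .
\]
Since $H$ is arbitrary, $-\pi_*\ch_2(\cG)$ is pseudo-effective.
\hfill $\Box$

\section{Hodge classes on a fibre product}

We now work under the hypotheses of Theorem \ref{thm2}. At each point of $X=S\times_BZ$, at least one of $f$ and $g$ is a submersion. Hence $X$ is a smooth hypersurface of $S\times Z$, and in particular it is K\"ahler. The projections
\[
\pi:X\to S,\qquad q:X\to Z
\]
are fibrations, so $X$ is connected. It is not projective, since otherwise its image $Z$ would be a Moishezon surface and hence projective.

Let $F_Z$ be the fibre class of $g$. For $c\in H^2(S,\Q)$ and $z\in H^2(Z,\Q)$, the projection formula gives
\begin{equation}\label{proj}
\pi_*(\pi^*c\cup q^*z)=(z\cdot F_Z)\,c,\qquad q_*(\pi^*c\cup q^*z)=(c\cdot F_S)\,z .
\end{equation}
Note also that $\pi^*F_S=q^*F_Z$. We first determine the second cohomology of $X$.

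\begin{lemma}\label{van}
$H^0(B,R^1f_*\Q\otimes R^1g_*\Q)=0$.
\end{lemma}

{\bf Proof. } Put $\mathcal{A}=R^1f_*\Q$ and $\mathcal{B}=R^1g_*\Q$. Let $B^\circ$ be the complement of the critical values of $f$ and $g$, and let $\tau$ be the multivalued period of $g$ on $B^\circ$.

The local system $\mathcal{B}|_{B^\circ}$ is irreducible. Indeed, if it had an invariant line, the monodromy would act in a suitable basis by integral translations of $\tau$. Then $e^{2\pi\sqrt{-1}\tau}$ would be a bounded holomorphic function on $B^\circ$, hence constant. This contradicts the assumption on $j$.

Moreover, $\mathcal{B}$ has non-trivial local monodromy at some critical value $b_0$ of $g$. Otherwise $\tau$ would extend locally across every puncture, and $j$ would be holomorphic on $B$.

A global section of $\mathcal{A}\otimes\mathcal{B}$ gives a morphism of local systems $\mathcal{A}^{*}\to\mathcal{B}$ on $B^\circ$. If it is non-zero, it is surjective. This is impossible, because $b_0$ is a regular value of $f$ and so $\mathcal{A}$ has trivial local monodromy there. Hence the section vanishes on $B^\circ$.

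To conclude, it suffices to show that the specialization maps $\mathcal{A}_b\to\mathcal{A}_{b'}$ and $\mathcal{B}_b\to\mathcal{B}_{b'}$ are injective, where $b\in B$ and $b'\in B^\circ$ is a nearby point. Let $U$ be a small disc around $b$. The group $\pi_1(f^{-1}(U))$ is a quotient of $\pi_1(f^{-1}(U\setminus\{b\}))$, which is an extension of $\mathbb{Z}$ by the image of $\pi_1(f^{-1}(b'))$. A small loop around a component of $f^{-1}(b)$ maps to a non-zero element of $\mathbb{Z}$ and is contractible in $f^{-1}(U)$. So the image of $\pi_1(f^{-1}(b'))$ has finite index in $\pi_1(f^{-1}(U))$, and restriction on $H^1(\cdot,\Q)$ is injective. The same argument applies to $g$.
\hfill $\Box$

\begin{lemma}\label{H2}
$H^2(X,\Q)=\pi^*H^2(S,\Q)+q^*H^2(Z,\Q)$.
\end{lemma}

{\bf Proof. } By the relative K\"unneth formula, the derived direct image of $\Q_X$ on $B$ is $Rf_*\Q\otimes Rg_*\Q$. Since the fibres are connected, there are exact triangles
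\[
\Q\to Rf_*\Q\to K_f,\qquad \Q\to Rg_*\Q\to K_g,
\]
with $K_f$ and $K_g$ concentrated in degrees at least one. Tensor the second triangle with $Rf_*\Q$, and the first with $K_g$. We get exact sequences
\begin{gather*}
H^2(S,\Q)\xrightarrow{\ \pi^*\ }H^2(X,\Q)\xrightarrow{\ \rho\ }\mathbb{H}^2(B,Rf_*\Q\otimes K_g),\\
\mathbb{H}^2(B,K_g)\to\mathbb{H}^2(B,Rf_*\Q\otimes K_g)\to\mathbb{H}^2(B,K_f\otimes K_g).
\end{gather*}
The complex $K_f\otimes K_g$ starts in degree two, with the sheaf $R^1f_*\Q\otimes R^1g_*\Q$. So the last group is zero by Lemma \ref{van}. The map $H^2(Z,\Q)\to\mathbb{H}^2(B,K_g)$ is surjective because $H^3(B,\Q)=0$. Hence $\rho\circ q^*$ is surjective, and the lemma follows from the first sequence.
\hfill $\Box$

\begin{lemma}\label{hodge}
We have $\pi_*\Hdg^4(X)=F_S^\perp$. More precisely, if $\sigma\in H^2(Z,\Q)$ satisfies $\sigma\cdot F_Z=1$ and $c\in F_S^\perp$, then $\pi^*c\cup q^*\sigma$ is a Hodge class with direct image $c$.
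\end{lemma}

{\bf Proof. } First we note that
\begin{equation}\label{NSZ}
z\cdot F_Z=0\quad\text{for all } z\in\NS(Z)_{\Q}.
\end{equation}
Otherwise $(z+mF_Z)^2>0$ for a suitable integer $m$. A compact surface carrying a line bundle of positive square is projective (\cite{BHPV}, IV.6), and $Z$ is not.

If $\gamma\in\Hdg^4(X)$, then $q_*\gamma\in\NS(Z)_{\Q}$. Therefore
\[
\pi_*\gamma\cdot F_S=\gamma\cdot\pi^*F_S=\gamma\cdot q^*F_Z=q_*\gamma\cdot F_Z=0 .
\]

Conversely, let $\gamma=\pi^*c\cup q^*\sigma$, with $c$ and $\sigma$ as in the statement. Such a $\sigma$ exists because $Z$ is K\"ahler, so that $F_Z\ne0$. By (\ref{proj}) we have $\pi_*\gamma=c$ and $q_*\gamma=0$. A rational class of degree four on a K\"ahler threefold is of type $(2,2)$ exactly when it pairs to zero with $H^{2,0}$. By Lemma \ref{H2},
\[
H^{2,0}(X)=\pi^*H^{2,0}(S)+q^*H^{2,0}(Z).
\]
The class $\gamma$ pairs to zero with the first summand because $c$ has type $(1,1)$. It pairs to zero with the second because $q_*\gamma=0$.
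\hfill $\Box$

\medskip

{\bf Proof of Theorem \ref{thm2}. } We first show that
\begin{equation}\label{chern}
\pi_*\Ch^4(X)=V_f .
\end{equation}
By Lemma \ref{hodge}, the left side is contained in $F_S^\perp$. By Proposition \ref{pos}, it is spanned by pseudo-effective classes. These lie in $V_f$ by Lemma \ref{vert}. Conversely, let $D$ be a component of $f^{-1}(b)$ and let $x\in g^{-1}(b)$. Then $D\times\{x\}$ is a curve in $X$, its class lies in $\Ch^4(X)$, and its direct image is $[D]$. This proves (\ref{chern}).

By Lemma \ref{hodge} and (\ref{chern}), the map (\ref{iso}) is well defined and surjective. For injectivity, let $\gamma$ be a Hodge class with $\pi_*\gamma\in V_f$. After subtracting an element of $\Ch^4(X)$, we may assume that $\pi_*\gamma=0$. Put $z=q_*\gamma\in\NS(Z)_{\Q}$, choose an ample class $H$ on $S$, and set
\[
\gamma'=\frac{1}{H\cdot F_S}\,\pi^*H\cup q^*z\in\Ch^4(X).
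\]
By (\ref{proj}) and (\ref{NSZ}), we have $\pi_*\gamma'=0$ and $q_*\gamma'=z$. So $\gamma-\gamma'$ pairs to zero with $\pi^*H^2(S,\Q)+q^*H^2(Z,\Q)$. Lemma \ref{H2} and Poincar\'e duality give $\gamma=\gamma'$.
\hfill $\Box$

\section{Construction of the counterexamples}

Start with an elliptic K3 surface that has a section and $24$ nodal fibres. Proposition \ref{kod} gives a non-projective K\"ahler K3 surface $g:Z\to\PP^1$ with $24$ nodal fibres and non-constant $j$-invariant.

Fix $d\ge3$, and let $S$ be the blow-up of $\PP^2$ at the $d^2$ base points of a general pencil of curves of degree $d$. The pencil defines a fibration $f:S\to\PP^1$ with irreducible fibres. The exceptional curves $e_1,\dots,e_{d^2}$ are disjoint sections of $f$. After composing $f$ with a general automorphism of $\PP^1$, we may assume that $f$ and $g$ have no common critical value. Set
\[
X_d=S\times_{\PP^1}Z .
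\]
Each surface $Y_i=\pi^{-1}(e_i)$ is mapped isomorphically onto $Z$ by $q$. Let $\iota_i:Z\to X_d$ be the corresponding embedding.

\begin{lemma}\label{sc}
The threefold $X_d$ is simply connected.
\end{lemma}

{\bf Proof. } Let $S^\circ\subset S$ be the complement of the fibres of $f$ over the critical values of $g$. Over $S^\circ$ the map $\pi$ is a fibre bundle. Choose a fibre $E$ over a point of $e_1\cap S^\circ$. There is an exact sequence
\[
\pi_1(E)\to\pi_1(\pi^{-1}(S^\circ))\to\pi_1(S^\circ)\to1,
\]
and the middle group surjects onto $\pi_1(X_d)$.

Since $S$ is simply connected, $\pi_1(S^\circ)$ is normally generated by small loops around the removed curves. The fibres of $g$ are reduced, so $\pi$ has a local section near every point of $S$. Each of the small loops therefore lifts to a loop that is contractible in $X_d$. It follows that $\pi_1(E)\to\pi_1(X_d)$ is surjective. This map factors through $\pi_1(Y_1)$, which is trivial because $Y_1$ is a K3 surface.
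\hfill $\Box$

\begin{lemma}\label{prod}
For every compact K\"ahler manifold $M$, the K\"unneth decomposition identifies $\Ch^*(M\times\PP^k)$ with $\Ch^*(M)\otimes H^*(\PP^k,\Q)$.
\end{lemma}

{\bf Proof. } The second algebra is clearly contained in the first. Let $\pr:M\times\PP^k\to M$ be the projection, and let $\cF$ be a coherent sheaf on the product. The Koszul resolution of the diagonal of $\PP^k$ (Beilinson \cite{Be}) gives the identity
\[
[\cF]=\sum_{i,j}(-1)^{i+j}\bigl[\pr^*R^j\pr_*\bigl(\cF\otimes\Omega^i_{\PP^k}(i)\bigr)\otimes\cO_{\PP^k}(-i)\bigr]
\]
in the Grothendieck group. The direct images are coherent. So every homogeneous component of $\ch(\cF)$ lies in $\Ch^*(M)\otimes H^*(\PP^k,\Q)$.
\hfill $\Box$

\medskip

{\bf Proof of Theorem \ref{thm1}. } The surface $S$ has Picard number $d^2+1$, and $V_f=\Q F_S$. By Theorem \ref{thm2},
\[
\dim_{\Q}\Hdg^4(X_d)/\Ch^4(X_d)=d^2-1 .
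\]
Together with Lemma \ref{sc}, this proves the first assertion.

Explicitly, the class (\ref{gamma}) equals $\pi^*(e_1-e_2)\cup q^*\sigma$. It is a Hodge class by Lemma \ref{hodge}. Its direct image $e_1-e_2$ has square $-2$, so it is not a multiple of $F_S$. By (\ref{chern}), $\gamma\notin\Ch^4(X_d)$.

Now let $2\le p\le n-1$, and let $h$ be the hyperplane class of $\PP^{n-3}$. Since $0\le p-2\le n-3$, the class $h^{p-2}$ is non-zero. The manifold $M=X_d\times\PP^{n-3}$ is simply connected and K\"ahler, and $\gamma\otimes h^{p-2}\in\Hdg^{2p}(M)$. By Lemma \ref{prod}, this class does not lie in $\Ch^{2p}(M)$.
\hfill $\Box$

\medskip

On a projective manifold, a Hodge class in the image of a Gysin map is the image of a Hodge class, because polarized Hodge structures are semisimple. Whether this remains true for surfaces in K\"ahler threefolds is a point that arises in Lin's work \cite{Li} on the Oguiso--Peternell problem. The class $\gamma$ shows that it does not.

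\begin{corollary}
The Hodge class $\gamma\in\Hdg^4(X_d)$ is the Gysin image of a rational class on the smooth surface $Y_1\sqcup Y_2$. It is not a sum of classes $\iota_*\ell$, where $\iota:Y\to X_d$ is a holomorphic map from a connected compact K\"ahler surface and $\ell\in\Hdg^2(Y)$.
\end{corollary}

{\bf Proof. } The first statement is (\ref{gamma}). For the second, Lemma \ref{line}(2) shows that $\pi(\iota(Y))$ is contained in an irreducible curve $D$. So $\pi_*\iota_*\ell$ is a multiple of $[D]$. It is orthogonal to $F_S$ by Lemma \ref{hodge}, and hence it lies in $\Q F_S$. The class $\pi_*\gamma=e_1-e_2$ does not.
\hfill $\Box$

\medskip

If one does not ask for simple connectivity, the product of a curve and a surface is already a counterexample.

\begin{corollary}
Let $g:Z\to B$ be a non-projective compact K\"ahler elliptic surface with non-constant $j$-invariant, and let $C$ be a smooth projective curve. Then
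\[
\Hdg^4(C\times Z)/\Ch^4(C\times Z)\cong\mathrm{Hom}(\mathrm{Jac}\,C,\mathrm{Jac}\,B)\otimes\Q .
\]
In particular, (\ref{HC}) fails on $B\times Z$ whenever $B$ has positive genus.
\end{corollary}

{\bf Proof. } Apply Theorem \ref{thm2} to the projection $f:S=C\times B\to B$, which has no critical values. The space $\NS(S)_{\Q}$ is the orthogonal sum of $\mathrm{Hom}(\mathrm{Jac}\,C,\mathrm{Jac}\,B)\otimes\Q$ and the plane spanned by the two fibre classes. Hence $F_S^\perp/V_f$ is the first summand.
\hfill $\Box$

\medskip

Such surfaces exist over every curve $B$. One pulls back the Jacobian K3 surface above by a general covering $B\to\PP^1$ and applies Proposition \ref{kod}.

We end by justifying the remark on tori made in the introduction. Let $T$ be a complex torus of dimension $n$, with dual $\hat T$. The cohomological Fourier transform is an isomorphism from $\Hdg^2(\hat T)$ onto $\Hdg^{2n-2}(T)$. By the Grothendieck--Riemann--Roch theorem \cite{Le}, it sends $c_1(L)$ to $\ch_{n-1}$ of the Fourier--Mukai transform of $L$. Thus $\Ch^{2n-2}(T)=\Hdg^{2n-2}(T)$.

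\end{document}
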